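\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}

\title[Derivatives of Lyapunov exponents and absolute continuity]
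{Derivatives of Lyapunov exponents and absolute continuity of center foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integrated stable, center and unstable Lyapunov exponents are
continuously differentiable on the space of volume-preserving, center bunched, partially
hyperbolic $C^2$ diffeomorphisms. This space contains all volume-preserving partially hyperbolic $C^2$
diffeomorphisms with one-dimensional center. The critical points are rigid. Among accessible
perturbations of time-one maps of geodesic flows in any dimension, and of isometric extensions
with fibers of any dimension, the critical points of the center exponent are exactly the maps
for which volume has Lebesgue disintegration along the center foliation. We also show that,
in contrast with the case of surfaces, such a perturbation of a time-one map need not embed in a smooth flow.
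\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold $M$, with splitting
$TM=E^s\oplus E^c\oplus E^u$, and suppose that $f$ preserves a smooth probability measure $m$.
The \emph{integrated Lyapunov exponents} of $f$ are
$$
\Lambda^*(f)=\int_M\log J^*\,dm,\qquad J^*=\big|\det Df|E^*\big|,\qquad *\in\{s,c,u\}.
$$
They add up to zero and vary continuously with $f$. The formula promises little more. The
bundles are in general only H\"older continuous, both in the point and in the diffeomorphism,
and there is no structural stability with which to straighten them.

The number $\Lambda^c$ is tied to the geometry of the center foliation $\cW^c$.
One says that $m$ has \emph{Lebesgue disintegration} along $\cW^c$ if its conditional measures
on local center leaves are almost surely equivalent to the Riemannian volume of the leaves.
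Shub and Wilkinson~\cite{SW} discovered that a nonzero center exponent can destroy this weak
form of absolute continuity; see also~\cite{RW}. Avila, Viana and Wilkinson~\cite{AVW}
then studied all volume-preserving perturbations of the time-one map of the geodesic flow of a
negatively curved surface. They proved that the disintegration is either atomic or Lebesgue,
and that in the second case the perturbation embeds in a smooth flow. Compact center leaves
are treated in~\cite{AVW2}.

In these settings Lebesgue disintegration forces $\Lambda^c=0$. The converse fails, as Katok's
example~\cite{Mi} shows, so the value of the center exponent does not detect absolute
continuity. We prove that the exponent has a derivative, and that the derivative does detect it.

\subsection{Differentiability of the exponents}

Let $\cP$ be the set of $m$-preserving $C^2$ diffeomorphisms of $M$ that are partially
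hyperbolic and center bunched. The definitions are recalled in Section~\ref{s.prelim}. Center
bunching is automatic when $\dim E^c=1$. A family $(f_t)$ is \emph{of class $C^2$} if
$(t,x)\mapsto f_t(x)$ is $C^2$. Its velocity $X_t=(\partial_tf_t)\circ f_t^{-1}$ is then a
divergence-free $C^1$ vector field. We write $\|X\|_{1,1}=\int(|X|+|\nabla X|)\,dm$.

\begin{main}\label{t.A}
For each $f\in\cP$ and $*\in\{s,c,u\}$ there is a linear functional $D^*_f$ on divergence-free
$C^1$ vector fields such that
$$
\frac{d}{dt}\Lambda^*(f_t)=D^*_{f_t}(X_t)
$$
for every $C^2$ family in $\cP$. The functional $D^*_f$ is bounded for the norm
$\|\cdot\|_{1,1}$ and depends continuously on $f$ in the $C^2$ topology. In particular,
$\Lambda^s$, $\Lambda^c$ and $\Lambda^u$ are $C^1$ functions on every $C^2$ family in $\cP$
with finitely many parameters.
\end{main}

No ergodicity, mixing, accessibility or dynamical coherence is assumed, and nothing is assumed
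about the H\"older exponents of the splitting. We call $f$ \emph{critical} if $D^c_f=0$. Near
a noncritical map the level sets of $\Lambda^c$ are $C^1$ hypersurfaces, by the implicit
function theorem. This makes precise the description in~\cite{AVW} of a vanishing center
exponent as a condition of codimension one. Critical maps are very special.

\begin{main}\label{t.B}
Let $f\in\cP$ and $a,b\in\RR$. If $aD^u_f+bD^s_f=0$, then $a\log J^u+b\log J^s$ is
cohomologous to a constant through a H\"older continuous function. In particular, if $f$ is
critical, then $\log J^c$ is cohomologous to a constant through a H\"older continuous function.
\end{main}

So at a critical point all invariant measures have the same sum of center exponents.

\subsection{Critical points and absolute continuity}

Let $c=\dim E^c$. A \emph{center volume} is a continuous nowhere vanishing section $Z$ of
$\bigwedge^cE^c$, defined up to sign. It is \emph{divergence free} if $\int d\xi(Z)\,dm=0$ for
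every smooth $(c-1)$-form $\xi$ supported in a small ball. Equivalently, the form $\iota_Zm$,
whose kernel is $E^c$, is closed in the weak sense. We call $f$ \emph{neutral} if
$\sup_{n\in\ZZ}\|Df^n|E^c\|<\infty$.

\begin{main}\label{t.C}
Every neutral $f_0\in\cP$ has a $C^1$ neighborhood $\cU$ with the following property. An
accessible, dynamically coherent $C^\infty$ diffeomorphism $f\in\cU\cap\cP$ is critical if and
only if it has a divergence-free center volume that $Df$ multiplies by a constant.
\end{main}

For one-dimensional center the statement becomes global. Criticality is the same as the
presence of a continuous symmetry.

\begin{corollary}\label{c.flow}
Let $f\in\cP$ be $C^\infty$, accessible and not Anosov. Suppose that $E^c$ is one-dimensional
and carries a $Df$-invariant orientation. Then $f$ is critical if and only if it commutes with
an $m$-preserving flow generated by a continuous nowhere vanishing vector field.
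\end{corollary}

We can now characterize Lebesgue disintegration in the two classical families.

\begin{main}\label{t.D}
Let $f_0$ be either
\begin{itemize}
\item[(i)] the time-one map of the geodesic flow of a closed negatively curved manifold of any
dimension, with $m$ the Liouville measure, or
\item[(ii)] a neutral element of $\cP$ whose center leaves are the fibers, of any dimension, of
a smooth fibration over an Anosov diffeomorphism.
\end{itemize}
For every accessible $f\in\Diff^\infty_m(M)$ sufficiently $C^1$ close to $f_0$, the following
are equivalent:
\begin{enumerate}
\item $m$ has Lebesgue disintegration along $\cW^c$;
\item $f$ is critical.
\end{enumerate}
In case {\rm (i)} accessibility is automatic, and these conditions are also equivalent to each of:
\begin{enumerate}
\item[(3)] $f$ is the time-one map of an $m$-preserving flow generated by a continuous nowhere
vanishing vector field;
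\item[(4)] $\Lambda^c(f)=0$ and the metric entropy of $m$ is differentiable at $f$ along every
$C^2$ family.
\end{enumerate}
\end{main}

The equivalence of (1) and (3) is essentially contained in~\cite{AVW}, where it is also shown
that for surfaces the flow is smooth. That last step uses one-dimensional stable and unstable
leaves. In higher dimension, smoothness has been obtained under additional hypotheses on the
Lyapunov spectrum~\cite{BX} or on the centralizer~\cite{DWX}. Some such hypothesis is needed.

\begin{main}\label{t.E}
Let $\varphi_t$ be the geodesic flow of a closed, negatively curved, locally symmetric manifold
of dimension at least $3$. Then $\varphi_1$ is a $C^\infty$ limit of $m$-preserving
diffeomorphisms $f$ such that $m$ has Lebesgue disintegration along $\cW^c$, the foliation
$\cW^c$ is not $C^1$, and $f$ is not the time-one map of any $C^1$ flow.
\end{main}

Thus the theorem of~\cite{AVW} does not extend as stated to any higher dimension, while its
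variational form, Theorem~\ref{t.D}, holds in all of them. We do not decide whether the flow in
(3) must be smooth when the metric is not locally symmetric. Nor do we know whether
Theorem~\ref{t.C} holds far from neutral maps.

\subsection{Earlier work on the regularity of exponents}

For Anosov systems, the smooth dependence of exponents and entropy rests on structural
stability and the thermodynamic formalism~\cite{KKPW,Co,Ru97}. In the partially hyperbolic
case, Shub and Wilkinson~\cite{SW} and Ruelle~\cite{Ru03} expanded the exponents at linear
maps, and Dolgopyat~\cite{Do} did so at rapidly mixing elements of Anosov actions. These are
expansions at special base points. Baraviera and Bonatti~\cite{BB} showed that the exponents
are not locally constant in the $C^1$ topology.

The closest work is that of Saghin, Valenzuela-Henr\'iquez and V\'asquez~\cite{SVV}. They
differentiate the exponent of an invariant bundle at any map for which the H\"older exponents
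of the bundle and of its complement add up to more than one. Under further regularity
assumptions they relate critical points to a product structure of the volume. We take from them
the expression of the derivative as a pairing $\int(\cL_X\omega)(V)\,dm$, in which $V$ spans
$E^u$ and the form $\omega$ has kernel $E^s\oplus E^c$.

Our main task is to give this pairing a meaning without any such regularity. The form $\omega$
is determined by the future of an orbit, and so it is regular along $E^s$. The multivector $V$
is determined by the past, and center bunching makes it regular along $E^c\oplus E^u$. We split
$X$ accordingly and integrate one part by parts. This produces a divergence, akin to Ruelle's
unstable divergence~\cite{Ru97}. Here that divergence is unbounded, because the center
foliation may be pathological. We therefore work with finite pieces of orbits, and show that
the divergence grows more slowly than the approximations converge. No rate of mixing is used.
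Such rates are a delicate matter even near time-one maps; see Tsujii and Zhang~\cite{TZ}.

\section{Preliminaries}\label{s.prelim}

Throughout, $M$ is closed, connected and oriented. We fix a Riemannian metric with volume $m$,
and $\nabla$ is its Levi-Civita connection. For an invertible linear map,
$\co(A)=\|A^{-1}\|^{-1}$.

\subsection{Partially hyperbolic diffeomorphisms}

A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant
splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and an iterate $g=f^N$ such that,
at every point,
$$
\|Dg|E^s\|<\min\{1,\co(Dg|E^c)\},\qquad \max\{1,\|Dg|E^c\|\}<\co(Dg|E^u).
$$
It is \emph{center bunched} if $N$ can be chosen so that also
$$
\|Dg|E^s\|<\frac{\co(Dg|E^c)}{\|Dg|E^c\|},\qquad
\frac{\|Dg|E^c\|}{\co(Dg|E^c)}<\co(Dg|E^u).
$$
These conditions are $C^1$ open. We put $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$.

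The bundles $E^s$ and $E^u$ are tangent to foliations $\cW^s$ and $\cW^u$. The map is
\emph{accessible} if any two points are joined by a path made of finitely many arcs in leaves
of these foliations. It is \emph{dynamically coherent} if $E^{cs}$ and $E^{cu}$ are tangent to
invariant foliations, whose intersection is then $\cW^c$. In that case any two nearby points
$x,y$ determine points
\begin{equation}\label{e.product}
z\in\cW^c_\loc(x),\quad z'\in\cW^s_\loc(z)\quad\text{with}\quad y\in\cW^u_\loc(z'),
\end{equation}
and the three legs have length $O(d(x,y))$.

The following results are used only from Section~\ref{s.neutral} on.
\begin{itemize}
\item[(F1)] An accessible $f\in\cP$ is ergodic~\cite{BW}.
\item[(F2)] If $f\in\cP$ is accessible, $w$ is measurable, and $w\circ f-w$ agrees almost
everywhere with a H\"older function, then $w$ agrees almost everywhere with a continuous
function~\cite[Theorem A]{Wi}.
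\item[(F3)] If $f$ is accessible, the number and the lengths of the arcs needed to join two
points are uniformly bounded~\cite[Section 4]{Wi}.
\item[(F4)] A neutral map is dynamically coherent~\cite[Section 7]{HHU}.
\item[(F5)] Let $f$ be $C^\infty$, dynamically coherent, and $C^1$ close enough to a neutral
map. Then the center leaves, and the local stable and unstable holonomies between them, are
uniformly $C^2$. The Jacobian of such a holonomy tends uniformly to $1$ as the two leaves
approach each other~\cite{HPS,PSW,Wi}.
\end{itemize}

\subsection{A pairing between forms and multivectors}

We use forms and multivector fields that are defined only up to sign. Every expression below is
either local or independent of the signs.

Let $\omega$ be a $C^1$ form and $V$ a multivector field of the same degree, with
$\omega(V)\neq0$ everywhere. For a $C^1$ vector field $X$, not necessarily divergence free, put
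$$
B(\omega,V;X)=\int\frac{(\cL_X\omega)(V)}{\omega(V)}\,dm ,
$$
where $\cL_X$ is the Lie derivative. Rescaling $V$ has no effect on $B$. If $\phi$ is a $C^1$
function and $f\in\cP$, then
\begin{align}
B(e^\phi\omega,V;X)&=B(\omega,V;X)-\int\phi\,\Div X\,dm,\label{e.rescale}\\
B(f^*\omega,f^*V;f^*X)&=B(\omega,V;X).\label{e.natural}
\end{align}
If $V$ is $C^1$, then integrating the derivative of $\log|\omega(V)|$ along $X$ gives
\begin{equation}\label{e.parts}
B(\omega,V;X)=-\int\Big(\frac{\omega(\cL_XV)}{\omega(V)}+\log|\omega(V)|\,\Div X\Big)\,dm .
\end{equation}
We use \eqref{e.parts} as the definition of $B$ when $V$ is $C^1$ and $\omega$ is only
continuous.

\section{Approximate splittings}\label{s.approx}

Fix $f_0\in\cP$. For $g=f_0^N$ put
$$
\delta(x)=\frac{\|Dg|E^{cs}_x\|}{\co(Dg|E^u_x)},\qquad
\kappa(x)=\max\Big\{1,\frac1{\co(Dg|E^{cu}_x)}\Big\}.
$$
By domination and center bunching, we may replace $N$ by a multiple so that $\delta\kappa<1/4$
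everywhere, and so that the same holds for $f_0^{-1}$. This is the only use of center bunching
in the proofs of Theorems~\ref{t.A} and~\ref{t.B}.

Choose narrow cone fields around $E^s$, $E^u$, $E^{cs}$ and $E^{cu}$. Then choose a smooth
splitting $TM=S_0\oplus C_0\oplus U_0$ very close to that of $f_0$, and a small $C^1$
neighborhood $\cU$ of $f_0$. For $f\in\cU\cap\cP$ and $n\ge0$ define the $C^1$ distributions
\begin{align*}
U_n&=f^n_*U_0, & G_n^-&=f^n_*(C_0\oplus U_0),\\
S_n&=f^{-n}_*S_0, & G_n^+&=f^{-n}_*(S_0\oplus C_0).
\end{align*}
They all lie in the corresponding cones. In particular, the splittings $S_j\oplus G_k^-$ and
$U_k\oplus G_j^+$ of $TM$ have angles bounded below independently of $j$ and $k$.

In what follows, $\theta\in(0,1)$ and $L>1$ depend only on $\cU$, and we increase them finitely
many times. Constants $C$, and those implied by $O(\cdot)$, may also depend on a bound for the
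$C^2$ norm of $f$. By the usual cone estimates, the four distributions are at distance
$O(\theta^n)$ from the bundles $E^u$, $E^{cu}$, $E^s$, $E^{cs}$ of $f$, which we regard as the
terms with $n=\infty$. Moreover,
\begin{equation}\label{e.contract}
\|Df^i|S_n\|+\|Df^{-i}|U_n\|\le C\theta^i\qquad(0\le i\le n\le\infty).
\end{equation}

Let $V_k$ be the unit multivector spanning $U_k$, and let $\omega_j$ be the unit decomposable
form with kernel $G_j^+$. Their local signs are chosen so that all the $V_k$ are close to each
other, and likewise the $\omega_j$.

\subsection{Derivatives of the distributions}

\begin{lemma}\label{l.derivatives}
The following estimates hold.
\begin{itemize}
\item[(a)] The derivatives of $U_n$ and $G_n^-$ in the direction of a vector $Y$ are at most
$C\sum_{i=0}^n\theta^i|Df^{-i}Y|$. Those of $S_n$ and $G_n^+$ are at most
$C\sum_{i=0}^n\theta^i|Df^{i}Y|$.
\item[(b)] There are functions $\delta_k>0$ such that $|V_{k+1}-V_k|\le C\delta_k$ and
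$$
\delta_k(x)\sum_{i=0}^k\|Df^{-i}|G^-_k(x)\|\le C\theta^k .
$$
\item[(c)] For $Y\in G_k^-$ we have $|\nabla_YV_k|\le C|Y|$ and
$|\nabla_Y(V_{k+1}-V_k)|\le C\theta^k|Y|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $A_k$ be the section of $\Hom(U_0,G_0^+)$ whose graph is $U_k$. Then
$A_{k+N}(f^Nx)=\Gamma_x(A_k(x))$, where $\Gamma$ is the graph transform of $Df^N$. It is $C^1$
in $x$ and analytic in $A$. The sections $A_0,\dots,A_N$ have bounded $C^1$ norms.

Enlarge $\delta$ and $\kappa$ slightly, keeping $\delta\kappa\le1/2$. If the cones and $\cU$
are small enough, then $\|\partial_A\Gamma_x\|\le\delta(x)$ on the unstable cone, and
$|Y|\le\kappa(x)|Df^NY|$ for $Y$ in the center-unstable cone at $x$. With respect to a fixed
smooth connection,
\begin{equation}\label{e.recursion}
\nabla_{Df^NY}A_{k+N}=\partial_A\Gamma(A_k)\,\nabla_YA_k+(\nabla_Y\Gamma)(A_k).
\end{equation}
The last term is $O(|Y|)$, and both $\partial_A\Gamma$ and $\nabla\Gamma$ are uniformly
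Lipschitz in $A$. Since $\delta\le1/2$, iteration of \eqref{e.recursion} gives (a) for $U_n$.
The other three families are also produced by contracting graph transforms, and the same
argument applies to them.

Write $k=qN+r$ with $0\le r<N$, and put $\delta_k(x)=\prod_{l=1}^q\delta(f^{-lN}x)$. Then
$|A_{k+1}-A_k|\le C\delta_k$. Since $\kappa\ge1$, for every $i\le k$ we have
$\|Df^{-i}|G_k^-(x)\|\le C\prod_{l=1}^q\kappa(f^{-lN}x)$. Hence the expression in (b) is at
most $C(k+1)2^{-q}$.

For (c), let $b_k$ and $e_k$ be the suprema, over unit vectors $Y\in G_k^-$, of
$|\nabla_YA_k|+|\nabla_YA_{k+1}|$ and of $|\nabla_Y(A_{k+1}-A_k)|$. The map $Df^N$ sends $G_k^-$
to $G^-_{k+N}$. So \eqref{e.recursion} and $\delta\kappa\le1/2$ give
$$
b_{k+N}\le\tfrac12b_k+C,\qquad e_{k+N}\le\tfrac12e_k+C(1+b_k)2^{-q}.
$$
Thus $b_k\le C$ and $e_k\le C(k+1)2^{-q}$. As $V_k(x)$ is a smooth function of $(x,A_k(x))$,
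the estimates for $V_k$ follow.
\end{proof}

By (a), the four distributions have $C^1$ norms at most $CL^n$. They converge at the rate
$\theta^n$, so the invariant bundles are $\beta$-H\"older for some $\beta\in(0,1)$ that depends
only on $\cU$.

\subsection{Divergence of a projected vector field}

The next estimate is the key to the proof. The full derivatives of $S_j$ and $G_k^-$ grow
quickly, but only certain traces of them enter the divergence, and those traces satisfy an
additive recursion.

\begin{lemma}\label{l.divergence}
Let $X$ be a $C^1$ vector field on an open set. Write $X=X_S+X_G$ with $X_S\in S_j$ and
$X_G\in G_k^-$. Then, pointwise and with $C$ independent of $j$ and $k$,
$$
|\Div X_S|+|\Div X_G|\le C\Big(|\nabla X|+|X|\sum_{i=0}^k\|Df^{-i}|G_k^-\|\Big).
$$
\end{lemma}

\begin{proof}
Let $F$ and $G$ be complementary $C^1$ distributions, with projections $\pi_F$ and $\pi_G$. For
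a local section $Y$ of $G$ put
$$
\eta_{G,F}(Y)=\tr(\pi_F\nabla Y),
$$
where $\nabla Y$ is the endomorphism $v\mapsto\nabla_vY$. Since $\pi_F$ vanishes on $G$, this
depends only on the value of $Y$ at the point. From
$\Div X_G=\tr(\pi_G\nabla X_G)+\tr(\pi_F\nabla X_G)$ and $X_G=X-X_F$ we obtain
\begin{equation}\label{e.div}
\Div X_G=\tr(\pi_G\nabla X)-\eta_{F,G}(X_F)+\eta_{G,F}(X_G).
\end{equation}

Next, $\nabla_{Df\,v}(f_*Y)=Df\,\nabla_vY+(\nabla Df)(v,Y)$. Apply $Df^{-1}\pi_{f_*F}=\pi_FDf^{-1}$
and take the trace in $v$. This gives
\begin{equation}\label{e.eta}
\big|\eta_{f_*G,f_*F}(Df\,Y)-\eta_{G,F}(Y)\big|\le C\|\pi_F\|\,|Y| .
\end{equation}

Pulling the pair $(G_k^-,S_j)$ back by $f^i$ gives the pair $(G^-_{k-i},S_{j+i})$, whose
projections are uniformly bounded. At $i=k$ the first member is the fixed smooth distribution
$G_0^-$, and the second enters $\eta$ only through the value of the projection at the point. So
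$\eta_{G_0^-,S_{j+k}}$ is uniformly bounded. Summing \eqref{e.eta}, we find
$$
|\eta_{G_k^-,S_j}(Y)|\le C\sum_{i=0}^k|Df^{-i}Y|\qquad(Y\in G_k^-).
$$
Pushing forward instead, and using \eqref{e.contract}, we find
$$
|\eta_{S_j,G_k^-}(Y)|\le C\sum_{i=0}^j|Df^{i}Y|\le C|Y|\qquad(Y\in S_j).
$$
Now \eqref{e.div} bounds $\Div X_G$, and $\Div X_S=\Div X-\Div X_G$.
\end{proof}

The lemma applied to $f^{-1}$ gives the corresponding bound for the splitting
$U_k\oplus G_j^+$, with $\sum_{i=0}^j\|Df^i|G_j^+\|$ on the right.

\section{Proof of Theorem A}

\subsection{Convergence of the pairing}

\begin{proposition}\label{p.key}
For all $0\le j\le\infty$, all $k\ge0$ and every $C^1$ vector field $X$,
$$
|B(\omega_j,V_{k+1};X)-B(\omega_j,V_k;X)|\le C\theta^k\|X\|_{1,1}.
$$
\end{proposition}

\begin{proof}
By \eqref{e.parts}, the case $j=\infty$ follows from that of finite $j$. Write
$\omega=\omega_j$, $V=V_k$, $V'=V_{k+1}$, and put
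$$
\Xi=\frac{V'}{\omega(V')}-\frac{V}{\omega(V)},\qquad \phi=\log\frac{\omega(V')}{\omega(V)} .
$$
The function $\phi$ is globally defined and $C^1$. By Lemma~\ref{l.derivatives}(b),
$|\Xi|+|\phi|\le C\delta_k\le C\theta^k$. The difference to be estimated is
$\int(\cL_X\omega)(\Xi)\,dm$.

Decompose $X=X_S+X_G$ along $S_j\oplus G_k^-$. Then
$$
\cL_X\omega=\nabla_{X_G}\omega+\nabla_{X_S}\omega+O(|\nabla X|).
$$
By Lemma~\ref{l.derivatives}(a) and \eqref{e.contract}, $|\nabla_{X_S}\omega|\le C|X|$. So the
last two terms contribute $O(\theta^k\|X\|_{1,1})$. For the first term, the product rule gives
$$
(\nabla_{X_G}\omega)(\Xi)=X_G(\phi)
-\Big(\frac{\omega(\nabla_{X_G}V')}{\omega(V')}-\frac{\omega(\nabla_{X_G}V)}{\omega(V)}\Big).
$$
The expression in parentheses is $O(\theta^k|X|)$ by Lemma~\ref{l.derivatives}(b) and (c).
Finally,
$$
\int X_G(\phi)\,dm=-\int\phi\,\Div X_G\,dm ,
$$
and $|\phi\,\Div X_G|\le C\theta^k(|\nabla X|+|X|)$ by Lemmas~\ref{l.derivatives}(b)
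and~\ref{l.divergence}.
\end{proof}

For every $C^1$ vector field $X$ we may therefore define
$$
D^u_f(X)=\lim_{k\to\infty}B(\omega_\infty,V_k;X).
$$
For fixed $k$, formula \eqref{e.parts} shows that $B(\omega_\infty,V_k;\cdot)$ is bounded for
$\|\cdot\|_{1,1}$ and depends continuously on $f$ in the $C^2$ topology. The convergence is
uniform, so $D^u_f$ has the same two properties.

Formula \eqref{e.parts} also gives
$|B(\omega_j,V_l;X)-B(\omega_\infty,V_l;X)|\le CL^l\theta^j\|X\|_{1,1}$. For every $l\le k$,
Proposition~\ref{p.key} then yields
$$
|B(\omega_j,V_k;X)-D^u_f(X)|\le C(\theta^l+L^l\theta^j)\|X\|_{1,1}.
$$
Take $l=\min\{k,\lfloor aj\rfloor\}$, where $a>0$ satisfies $L^a\le\theta^{-1/2}$. After
increasing $\theta$, we obtain
\begin{equation}\label{e.limit}
|B(\omega_j,V_k;X)-D^u_f(X)|\le C\theta^{\min\{j,k\}}\|X\|_{1,1}\qquad(j,k\ge0).
\end{equation}
We put
$$
D^s_f=D^u_{f^{-1}},\qquad D^c_f=-D^u_f-D^s_f .
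$$

Let $\hat J^u$ and $\hat J^s$ be the Jacobians of $Df$ on $TM/E^{cs}$ and on $TM/E^{cu}$. Their
logarithms differ from $\log J^u$ and $\log J^s$ by coboundaries of H\"older functions.

\begin{lemma}\label{l.equivariance}
For $*\in\{s,u\}$ and every $C^1$ vector field $X$,
$$
D^*_f(f^*X)-D^*_f(X)=\int\log\hat J^*\cdot(\Div X)\circ f\,dm .
$$
\end{lemma}

\begin{proof}
We have $f^*\omega_j=\pm J_j\,\omega_{j+1}$, where the positive $C^1$ functions $J_j$ converge
uniformly to $\hat J^u$. Also $f^*V_k$ is proportional to $V_{k-1}$, and
$\Div f^*X=(\Div X)\circ f$. By \eqref{e.natural} and \eqref{e.rescale},
$$
B(\omega_j,V_k;X)=B(\omega_{j+1},V_{k-1};f^*X)-\int\log J_j\cdot(\Div X)\circ f\,dm .
$$
Let $j,k\to\infty$. For $*=s$, apply the result to $f^{-1}$ and the vector field $f^*X$.
\end{proof}

\subsection{Differentiating finite-time exponents}

Let $(f_t)$ be a $C^2$ family in $\cP$. The problem is local in $t$, so we may assume that the
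family lies in $\cU$ and is bounded in $C^2$. Put
$$
\Phi_n(t)=\int\log\big|\big((f_t^n)^*\omega_0\big)(V_0)\big|\,dm .
$$
Up to a bounded error, $\Phi_n(t)$ is the sum over $0\le i<n$ of the integrals of
$\log|\det Df_t|U_i|$. Hence $\Phi_n(t)/n\to\Lambda^u(f_t)$.

For a $C^1$ form $\omega$ we have $\partial_t(f_t^*\omega)=f_t^*\cL_{X_t}\omega$. Therefore
$$
\partial_t\big((f_t^n)^*\omega_0\big)=\sum_{k=1}^n(f_t^k)^*\,\cL_{X_t}\,(f_t^{n-k})^*\omega_0 .
$$
Evaluate on $V_0$, divide by $((f_t^n)^*\omega_0)(V_0)$, and change variables by $f_t^k$ in the
$k$-th integral. Since $\Div X_t=0$, normalizing the forms has no effect, by \eqref{e.rescale}.
We obtain
$$
\Phi_n'(t)=\sum_{k=1}^nB(\omega_{n-k},V_k;X_t),
$$
where the forms and multivectors are those of $f_t$. By \eqref{e.limit},
$\Phi_n'(t)/n=D^u_{f_t}(X_t)+O(1/n)$ uniformly in $t$. So $\Lambda^u(f_t)$ is differentiable,
with the continuous derivative $D^u_{f_t}(X_t)$.

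The family $f_t^{-1}$ has velocity $-f_t^*X_t$, and $\Lambda^s(f_t)=-\Lambda^u(f_t^{-1})$. So
the derivative of $\Lambda^s(f_t)$ is $D^s_{f_t}(f_t^*X_t)$, which equals $D^s_{f_t}(X_t)$ by
Lemma~\ref{l.equivariance}. Finally $\Lambda^c=-\Lambda^u-\Lambda^s$. In a family with several
parameters all partial derivatives exist and are continuous. This proves Theorem~\ref{t.A}. \qed

\section{Critical points and the cohomological equation}

A functional that vanishes on divergence-free vector fields is a gradient. The potential of
this gradient will be the transfer function in Theorem~\ref{t.B}.

\begin{proposition}\label{p.potential}
Let $f\in\cP$, and suppose that $D=aD^u_f+bD^s_f$ vanishes on smooth divergence-free vector
fields. Then there is a H\"older function $P$ such that
$$
D(X)=\int P\,\Div X\,dm\qquad\text{for every $C^1$ vector field $X$.}
$$
\end{proposition}

\begin{proof}
Let $\Delta^{-1}$ be the inverse of the Laplacian on functions of mean zero. For smooth $X$,
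the field $X-\grad\Delta^{-1}\Div X$ is divergence free. So $D(X)=\langle P,\Div X\rangle$,
where $P$ is the distribution of mean zero defined by
$\langle P,\psi\rangle=D(\grad\Delta^{-1}\psi)$ for $\psi$ of mean zero. It suffices to show
that $P$ is a H\"older function, since smooth fields are dense for $\|\cdot\|_{1,1}$.

Write $D^u_f$ as the telescoping series of the functionals $B(\omega_\infty,V_k;\cdot)$, and do
the same for $D^s_f$. This gives $D=\sum_kD_k$, and accordingly $P=\sum_kP_k$. We bound $P_k$
in two ways.

First, $|D_k(X)|\le C\theta^k\|X\|_{1,1}$ by Proposition~\ref{p.key}. The operator
$\nabla\grad\Delta^{-1}$ is bounded on $L^{p'}$ for $1<p'<\infty$. By duality,
$$
\|P_k\|_{L^p}\le C_p\,\theta^k\qquad(1<p<\infty).
$$
Second, by \eqref{e.parts},
$$
D_k(X)=\int\big(\tr(Q_k\nabla X)+\langle q_k,X\rangle\big)\,dm,\qquad
\|Q_k\|_{C^\beta}+\|q_k\|_{\infty}\le CL^k .
$$
Thus $P_k$ is the sum of a classical pseudodifferential operator of order $0$ applied to $Q_k$
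and one of order $-1$ applied to $q_k$. The Schauder estimates give
$\|P_k\|_{C^\beta}\le CL^k$.

We now interpolate. With $s=\beta p/(\beta p+\dim M)$ we have
$\|P_k\|_\infty\le C\|P_k\|_{L^p}^s\|P_k\|_{C^\beta}^{1-s}$. For large $p$ the right side decays
exponentially in $k$. Interpolating between $C^0$ and $C^\beta$, we conclude that
$\|P_k\|_{C^{\beta'}}$ decays exponentially for some $\beta'>0$. So $P\in C^{\beta'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Let $P$ be given by Proposition~\ref{p.potential}. Since $f$ preserves $m$,
$$
D(f^*X)-D(X)=\int(P-P\circ f)\cdot(\Div X)\circ f\,dm .
$$
Compare this with Lemma~\ref{l.equivariance}. Every smooth function of mean zero is a
divergence, so
\begin{equation}\label{e.cohomological}
a\log\hat J^u+b\log\hat J^s=P-P\circ f+\text{const}.
\end{equation}
For the last assertion take $a=b=-1$, and note that $\log J^s+\log J^c+\log J^u$ is the
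coboundary of a H\"older function.
\end{proof}

\section{The nearly neutral case}\label{s.neutral}

In this section we prove Theorem~\ref{t.C}. Let $f_0$ be neutral, and let $\cU$, $\theta$ and
$\beta$ be as above. Put $\tau=\theta^\beta$, and fix $\eps>0$ with
\begin{equation}\label{e.eps}
e^{2\eps}\tau^{\beta/4}<1 .
\end{equation}
Shrink $\cU$ so that (F5) applies and $\|Df^n|E^c\|\le Ce^{\eps|n|}$ for all $f\in\cU$ and
$n\in\ZZ$. Fix an accessible, dynamically coherent $C^\infty$ map $f\in\cU\cap\cP$. From now on
constants may depend on $f$, and on the center volume under consideration.

A vector in the center-stable cone is comparable in length to its $E^{cs}$ component, and
likewise for the center-unstable cone. Hence
\begin{equation}\label{e.growth}
\|Df^i|G_n^+\|+\|Df^{-i}|G_n^-\|\le Ce^{\eps i}\qquad(0\le i\le n).
\end{equation}
Put $C_n=G_n^+\cap G_n^-$, so that $TM=S_n\oplus C_n\oplus U_n$. Write $X=X_S+X_C+X_U$ for the
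corresponding decomposition of a vector field. By Lemma~\ref{l.divergence}, applied to $f$ and
to $f^{-1}$,
\begin{equation}\label{e.divcomponents}
|\Div X_S|+|\Div X_C|+|\Div X_U|\le Ce^{\eps n}\|X\|_{C^1}.
\end{equation}

\subsection{Normalizing the derivative}

Let $\omega^u_n$ and $\omega^s_n$ be the unit decomposable forms with kernels $G_n^+$ and
$G_n^-$. Let $\alpha^0_n$ be the $c$-form with kernel $S_n\oplus U_n$ such that
$\alpha_n^0\wedge\omega_n^u\wedge\omega_n^s=\pm m$, and let $\alpha^0$ be its limit.

Evaluate $\cL_Xm=(\Div X)\,m$ on a basis adapted to $S_n\oplus C_n\oplus U_n$, and integrate.
The pairings $B$ of the three factors with their dual multivectors then add up to zero. By
\eqref{e.limit}, if $Z_n$ spans $\bigwedge^cC_n$, then
$$
B(\alpha_n^0,Z_n;X)=D^c_f(X)+O(\theta^n\|X\|_{C^1}).
$$

A center volume $Z$ has a dual form $\alpha=e^\phi\alpha^0$, determined by $\alpha(Z)=1$. Define
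$$
D_Z(X)=D^c_f(X)-\int\phi\,\Div X\,dm .
$$
This agrees with $D^c_f$ on divergence-free fields. By \eqref{e.rescale}, if $\alpha_n$ is a
smooth $c$-form with kernel $S_n\oplus U_n$ and close to $\alpha$, then
\begin{equation}\label{e.DZ}
|B(\alpha_n,Z_n;X)-D_Z(X)|\le C(\theta^n+\|\alpha_n-\alpha\|_\infty)\|X\|_{C^1}.
\end{equation}

Suppose that $f$ is critical, and take for $\phi$ the function $P$ that
Proposition~\ref{p.potential} associates with $D^c_f$. Then $D_Z=0$. We have
$f^*\alpha^0=\pm(\hat J^u\hat J^s)^{-1}\alpha^0$, so \eqref{e.cohomological} shows that
$f^*\alpha$ is a constant multiple of $\alpha$. Theorem~\ref{t.C} therefore follows from the
next statement.

\begin{proposition}\label{p.divfree}
Let $Z$ be a center volume with $Df\,Z=\pm e^\lambda Z\circ f$ for a constant $\lambda$. Then
$D_Z=0$ if and only if $Z$ is divergence free.
\end{proposition}

We fix such a $Z$ for the rest of the section, and put $w=\log|Z|$.

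\subsection{Smooth approximations of the center volume}

The first lemma is a quantitative form of the homogeneity argument of~\cite{AVW}.

\begin{lemma}\label{l.lipschitz}
The function $w$ is uniformly Lipschitz along center leaves, and $\beta$-H\"older on $M$.
\end{lemma}

\begin{proof}
We have $w\circ f-w=\log J^c-\lambda$, and $w$ is continuous. For $y\in\cW^s_\loc(x)$ this gives
$$
w(y)-w(x)=\sum_{i\ge0}\big(\log J^c(f^ix)-\log J^c(f^iy)\big).
$$
So $w$ is $\beta$-H\"older along stable leaves. Let $h$ be a local stable holonomy between
center leaves. Then $f^nhf^{-n}$ is again a holonomy, and its Jacobian tends to $1$ by (F5).
Hence $\log\Jac h(x)$ equals the same series with $y=h(x)$. Thus
\begin{equation}\label{e.holonomy}
w\circ h-w=\log\Jac h .
\end{equation}
The same statements hold for unstable leaves.

Let $x_0$ be a point where $w$ attains its maximum on $M$, and let $y\in M$. By (F3) and (F5),
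a composition $h$ of boundedly many local holonomies sends $x_0$ to $y$. It maps a neighborhood
of $x_0$ in its center leaf onto a neighborhood of $y$ of uniform size, with uniform $C^2$
bounds for $h$ and $h^{-1}$. For $y'=h(x')$ in that neighborhood, \eqref{e.holonomy} gives
$$
w(y')-w(y)=w(x')-w(x_0)+\log\frac{\Jac h(x')}{\Jac h(x_0)}\le C\,d(y,y').
$$
Exchanging $y$ and $y'$ gives the Lipschitz bound. The H\"older bound now follows from
\eqref{e.product}.
\end{proof}

\begin{lemma}\label{l.shadow}
Suppose that $d(f^ix,f^iy)\le t$ for $|i|\le n$, where $te^{\eps n}$ is sufficiently small. Then
there is $z\in\cW^c_\loc(x)$ with $d(x,z)\le Ct$ and $d(z,y)\le C\theta^n$. If $f$ itself is
neutral, it suffices that $t$ be small.
\end{lemma}

\begin{proof}
Take $z$ and $z'$ as in \eqref{e.product}. For $0\le i\le n$, the point $f^iz'$ stays within
$Cte^{\eps n}$ of $f^ix$, and hence close to $f^iy$. By induction on $i$, the points $f^iz'$ and
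$f^iy$ remain in a common local unstable leaf. So $d(z',y)\le C\theta^n$. In the past,
$f^{-i}z$ stays close to $f^{-i}x$ and $f^{-i}z'$ stays close to $f^{-i}y$. The same argument
in stable leaves gives $d(z,z')\le C\theta^n$. If $f$ is neutral, the factor $e^{\eps n}$ does
not appear.
\end{proof}

Let $d_n$ be the distance of the Riemannian metric $|Y|_n^2=\sum_{|i|\le n}|Df^iY|^2$. Then
$d(f^ix,f^iy)\le d_n(x,y)$ for $|i|\le n$. By \eqref{e.growth}, $|Y|_n\le Ce^{\eps n}|Y|$ for
$Y\in C_n$, and the same holds for $Y\in E^c$.

\begin{lemma}\label{l.smoothing}
Let $g$ be a continuous function with $|g(x)-g(y)|\le a$ whenever $d_n(x,y)\le t$. Then there is
a smooth function $\tilde g$ with $|\tilde g-g|\le2a$ and $|d\tilde g(Y)|\le2(a/t)|Y|_n$ for all $Y$.
\end{lemma}

\begin{proof}
Subdividing a minimizing path gives $|g(x)-g(y)|\le(a/t)\,d_n(x,y)+a$. So the function
$x\mapsto\inf_y\big(g(y)+(a/t)\,d_n(x,y)\big)$ lies between $g-a$ and $g$. It is
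$(a/t)$-Lipschitz for $d_n$, and we mollify it.
\end{proof}

The divergence of a smooth $c$-vector field $W$ is the $(c-1)$-vector field characterized by
$\int d\xi(W)\,dm=-\int\xi(\Div W)\,dm$.

\begin{lemma}\label{l.Zn}
For large $n$ there are smooth sections $Z_n$ of $\bigwedge^cC_n$ with $|Z_n-Z|\le C\tau^n$ and
$\Div Z_n=T_n+T_n'$, where
$$
T_n\in\textstyle\bigwedge^{c-1}C_n,\qquad |T_n|\le Ce^{\eps n},\qquad |T_n'|\le C\theta^ne^{2\eps n}.
$$
\end{lemma}

\begin{proof}
By Lemmas~\ref{l.lipschitz} and~\ref{l.shadow}, $|w(x)-w(y)|\le C\tau^n$ whenever
$d_n(x,y)\le\tau^n$. Lemma~\ref{l.smoothing} gives a smooth $w_n$ with $|w_n-w|\le C\tau^n$,
whose derivative along $C_n$ is $O(e^{\eps n})$. Let $Z_n$ be the section of length $e^{w_n}$.

Locally, let $Y_1,\dots,Y_c$ be the $C_n$ components of a fixed smooth frame of $C_0$. By
\eqref{e.divcomponents}, $\Div Y_i=O(e^{\eps n})$. By Lemma~\ref{l.derivatives}(a) and
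\eqref{e.growth}, all four distributions $S_n$, $U_n$, $G_n^\pm$ have bounded derivatives along
$C_n$, and so do the $Y_i$. Thus $[Y_i,Y_j]=O(1)$. Also $Z_n=g\,Y_1\wedge\dots\wedge Y_c$, where
$g$ is bounded and has derivative $O(e^{\eps n})$ along $C_n$.

The bracket of two sections of $G_0^-$, taken modulo $G_0^-$, is a fixed tensor. Push it forward
by $f^n$. The induced map $TM/G_0^-\to TM/G_n^-$ has norm $O(\theta^n)$, so \eqref{e.growth}
shows that $[Y_i,Y_j]$ is within $C\theta^ne^{2\eps n}$ of $G_n^-$. The same holds for $G_n^+$,
and therefore for $C_n$.

By the formula for $d\xi(Y_1,\dots,Y_c)$, the field $\Div Z_n$ is a sum of terms of two kinds:
$$
\pm\Div(gY_i)\bigwedge_{l\ne i}Y_l\qquad\text{and}\qquad
\pm g\,[Y_i,Y_j]\wedge\bigwedge_{l\ne i,j}Y_l .
$$
The lemma follows.
\end{proof}

\subsection{The derivative as a divergence}

Let $\alpha_n$ be the $c$-form with kernel $S_n\oplus U_n$ and $\alpha_n(Z_n)=1$. Then
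$|\alpha_n-\alpha|\le C\tau^n$.

\begin{lemma}\label{l.formula}
For every smooth vector field $X$,
$$
\Big|D_Z(X)+\int(\iota_X\alpha_n)(\Div Z_n)\,dm\Big|\le C\tau^{n/2}e^{\eps n}\|X\|_{C^1}.
$$
\end{lemma}

\begin{proof}
By Cartan's formula,
$$
B(\alpha_n,Z_n;X)=-\int(\iota_X\alpha_n)(\Div Z_n)\,dm+\int d\alpha_n(X\wedge Z_n)\,dm .
$$
In view of \eqref{e.DZ}, we must bound the last integral. We have $X_C\wedge Z_n=0$. The
components $X_U$ and $X_S$ play symmetric roles, so we treat $X_U$.

Pull back by $f^n$, writing
$$
\tilde\alpha=(f^n)^*\alpha_n,\qquad \tilde Z=(f^n)^*Z_n,\qquad W=(f^n)^*X_U .
$$
The integral becomes $\int d\tilde\alpha(W\wedge\tilde Z)\,dm$. The form $\tilde\alpha$ has
kernel $S_{2n}\oplus U_0$, and $\tilde Z$ spans $G_0^-\cap G_{2n}^+$. The field $W$ is a section
of $U_0$, and by \eqref{e.contract} and \eqref{e.divcomponents},
\begin{equation}\label{e.W}
|W|\le C\theta^n\|X\|_{C^1},\qquad |\Div W|\le Ce^{\eps n}\|X\|_{C^1}.
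\end{equation}

Let $\sigma$ be the unit $c$-form with kernel $S_0\oplus U_0$. On $G_0^-$ we have
$\tilde\alpha=\pm e^v\sigma$ for a smooth function $v$. Since the angles are bounded below,
$|\tilde\alpha|\le Ce^v$ and $|\tilde Z|\le Ce^{-v}$. Let $W'$ belong to a fixed smooth local
frame of $U_0$, and $Y_1,\dots,Y_c$ to one of $G_0^-$. As $\iota_{W'}\tilde\alpha=0$,
\begin{align*}
d\tilde\alpha(W',Y_1,\dots,Y_c)
&=W'\big(\tilde\alpha(Y_1,\dots,Y_c)\big)-\sum_i\tilde\alpha(Y_1,\dots,[W',Y_i],\dots,Y_c)\\
&=W'(v)\,\tilde\alpha(Y_1,\dots,Y_c)+O(e^v).
\end{align*}
By multilinearity and $\tilde\alpha(\tilde Z)=1$, we get
$d\tilde\alpha(W\wedge\tilde Z)=W(v)+O(|W|)$. It remains to estimate $\int W(v)\,dm$.

Here we use the invariance of $\alpha$. It gives
$|\alpha(\tilde Z)|=e^{-\lambda n}|\alpha(Z_n)|\circ f^n=e^{-\lambda n}(1+O(\tau^n))$. Since
$v=-\log|\sigma(\tilde Z)|$, it follows that
$$
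v=\lambda n+v_\infty+O(\tau^n),
$$
where $v_\infty$ is the logarithm of the ratio $|\alpha/\sigma|$ on the plane
$G_0^-\cap E^{cs}$. The function $v_\infty$ is $\beta$-H\"older and does not depend on $n$.
Mollifying it at scale $\theta^{n/2}$ gives a smooth $v'$ with $|v'-v_\infty|\le C\tau^{n/2}$
and $|dv'|\le C\theta^{-n/2}$. Then
$$
\int W(v)\,dm=\int W(v')\,dm-\int(v-v'-\lambda n)\,\Div W\,dm .
$$
By \eqref{e.W}, this is $O\big((\theta^{n/2}+\tau^{n/2}e^{\eps n})\|X\|_{C^1}\big)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.divfree}]
We mollify $\beta$-H\"older tensors at scale $\tau^{n/4}$. This changes them by
$O(\tau^{\beta n/4})$ and gives them $C^1$ norm $O(\tau^{-n/4})$. By \eqref{e.eps}, the quantities
$$
\tau^{\beta n/4}e^{\eps n},\qquad \tau^{n/4}e^{\eps n},\qquad \theta^ne^{2\eps n}
$$
all tend to zero. They bound the error terms below.

Suppose that $D_Z=0$, and let $\xi$ be a smooth $(c-1)$-form supported in a small ball. There is
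a unique section $X$ of $E^c$ such that $\iota_X\alpha=\xi$ on $\bigwedge^{c-1}E^c$. It is
$\beta$-H\"older; let $X_n$ be its mollification. By Lemmas~\ref{l.Zn} and~\ref{l.formula},
\begin{align*}
\int d\xi(Z_n)\,dm&=-\int\xi(\Div Z_n)\,dm\\
&=-\int(\iota_{X_n}\alpha_n)(\Div Z_n)\,dm+o(1)=D_Z(X_n)+o(1)=o(1).
\end{align*}
Hence $\int d\xi(Z)\,dm=0$.

Conversely, suppose that $Z$ is divergence free. Let $X$ be smooth and supported in a small
ball, and let $\xi_n$ be the mollification of $\iota_X\alpha$. By the same two lemmas,
$$
D_Z(X)=-\int\xi_n(\Div Z_n)\,dm+o(1)=\int d\xi_n(Z_n-Z)\,dm+o(1)=o(1).
$$
A partition of unity gives $D_Z=0$. This completes the proof of Theorem~\ref{t.C}.
\end{proof}

\section{Lebesgue disintegration}

\subsection{Constructing a continuous flow}

\begin{lemma}\label{l.flow}
Let $f\in\cP$ be neutral with $\dim E^c=1$, and let $Z$ be a continuous divergence-free vector
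field spanning $E^c$. Then $Z$ generates an $m$-preserving flow $\psi_t$ whose orbits are the
center leaves. In particular, $m$ has Lebesgue disintegration along $\cW^c$.
\end{lemma}

\begin{proof}
By (F4), $f$ is dynamically coherent. All iterates of a short integral curve of $Z$ are short.
So the curve lies in a center leaf by Lemma~\ref{l.shadow}, whose proof uses only
\eqref{e.product}. A continuous nowhere vanishing vector field on a one-dimensional leaf is
uniquely integrable. Hence $Z$ is uniquely integrable on $M$, and it generates a flow $\psi_t$.

Smoothing the closed form $\iota_Zm$ by the heat semigroup, we approximate $Z$ uniformly by
smooth divergence-free vector fields. By uniqueness of integral curves, their flows converge to
$\psi_t$. So $\psi_t$ preserves $m$. The conditional measures on local orbits are then
multiples of $dt$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.flow}]
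Suppose that $f$ is critical. By Theorem~\ref{t.B}, $\log J^c$ is cohomologous to a constant.
This constant is zero, since $f$ is not Anosov. So $f$ is neutral, and Theorem~\ref{t.C} applies
with $f_0=f$. It gives an invariant divergence-free center vector field, and
Lemma~\ref{l.flow} gives the flow.

Conversely, the generator of such a flow is divergence free and $Df$-invariant. Its iterates
are bounded in both directions of time, so it spans $E^c$. Thus $f$ is neutral, and it is
critical by Theorem~\ref{t.C}.
\end{proof}

\subsection{Proof of Theorem D}

The center foliation of $f_0$ is smooth. By~\cite{HPS}, every $f$ close to $f_0$ is dynamically
coherent and leaf conjugate to $f_0$. In case (i), $f$ is accessible~\cite{KK} and fixes every
center leaf. It moves each point $x$ along a positively oriented center arc $[x,f(x))$ that
depends continuously on $x$. In case (ii), the center leaves are the fibers of a continuous map
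$\pi$ with $\pi\circ f=A\circ\pi$, where $A$ is the Anosov diffeomorphism of the base.

\smallskip
\emph{Lebesgue disintegration implies criticality.}
We normalize the conditional measures $m_x$ along center leaves. In case (ii) we take them to be
probabilities. In case (i) they are $f$-invariant by~\cite[Proposition 3.3]{AVW}, and we follow
that paper in requiring $m_x([x,f(x)))=1$. In both cases $m_x$ depends only on the leaf, and
$f_*m_x=m_{f(x)}$.

Let $\rho(x)$ be the density of $m_x$ at $x$ with respect to the Riemannian volume of the leaf.
It is positive almost everywhere and satisfies $\rho=(\rho\circ f)\,J^c$. By (F2), we may take
$\log\rho$ to be continuous. The center volume $Z$ of length $1/\rho$ is then invariant. For
$\xi$ supported in a foliation box, $\int d\xi(Z)\,dm$ is an average of integrals of $d\xi$ over
local leaves, and these vanish by Stokes' theorem. So $Z$ is divergence free, and $f$ is
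critical by Theorem~\ref{t.C}.

\smallskip
\emph{The remaining implications in case} (i).
The map $f$ has an invariant center circle, so it is not Anosov. If it is critical,
Corollary~\ref{c.flow} gives a flow $\psi_t$ along the center leaves. Write
$f(x)=\psi_{T(x)}(x)$, where $T(x)$ is the time taken to cross $[x,f(x))$. The function $T$ is
continuous and $f$-invariant, hence constant by (F1). Rescaling time gives (3).

If (3) holds, the generator is $Df$-invariant and spans $E^c$. So (1) follows from
Lemma~\ref{l.flow}, and $\Lambda^c(f)=0$. Thus (1), (2) and (3) are equivalent.

Every $g\in\cP$ near $f$ is ergodic. By Pesin's formula, its entropy is
$\Lambda^u(g)+\max\{\Lambda^c(g),0\}$. When $\Lambda^c(f)=0$, Theorem~\ref{t.A} shows that this
is differentiable at $f$ along every family exactly when $D^c_f=0$. So (2) and (4) are equivalent.

\smallskip
\emph{Criticality implies Lebesgue disintegration in case} (ii).
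Let $Z$ be given by Theorem~\ref{t.C}, and let $g$ be a smooth function on the base. There is
$\theta_A<1$, depending only on $A$, such that two points whose $A$-orbits stay close for
$|i|\le n$ are at distance $O(\theta_A^n)$. We may assume that $\theta_Ae^\eps<1$.

Since $\pi$ is uniformly continuous, there is $t>0$ such that $d_n(x,y)\le t$ implies
$|g(\pi x)-g(\pi y)|\le C\theta_A^n$. By Lemma~\ref{l.smoothing}, there are smooth functions
$g_n$ converging uniformly to $g\circ\pi$, whose derivatives along $E^c$ are
$O(\theta_A^ne^{\eps n})$. For every smooth $(c-1)$-form $\xi$ supported in a small ball,
$$
0=\int d(g_n\xi)(Z)\,dm\longrightarrow\int(g\circ\pi)\,d\xi(Z)\,dm .
$$
As $g$ is arbitrary, $\int d\xi(Z)\,dm_x=0$ for almost every $x$. By separability, for almost
every $x$ this holds for all $\xi$ at once. So $Z\,m_x$ is locally a closed current of top
dimension on the compact leaf through $x$, and hence a constant multiple of the current of
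integration. That is, $m_x$ has density proportional to $1/|Z|$. \qed

\section{Flows that are not smooth}

We prove Theorem~\ref{t.E} by shearing along horospheres. Shears along a smooth invariant
foliation are a familiar source of non-rigid Anosov systems in higher dimension;
compare~\cite{dlL} and the introduction of~\cite{DLVY}.

Let $X_0$ generate $\varphi_t$. Since the metric is locally symmetric, the strong unstable
foliation $\cW^u$ of the flow is smooth. Its leaves have dimension $k\ge2$.

\subsection{Every shear has Lebesgue disintegration}

Let $h$ be a smooth $m$-preserving diffeomorphism, close to the identity, that moves each point
within its local leaf of $\cW^u$. Let $T$ be close to $1$, and put $f=h\circ\varphi_T$. The
unstable bundle of $f$ is $E^u=T\cW^u$, and $f^*X_0=X_0+W$ for a section $W$ of $E^u$. Hence
$$
(f^n)^*X_0=X_0+\sum_{i=0}^{n-1}(f^i)^*W
$$
converges uniformly to an $f$-invariant vector field $Z$, with $Z-X_0\in E^u$. So $Z$ spans the
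center bundle of $f$, and $f$ is neutral.

Each $(f^n)^*X_0$ is divergence free, and therefore so is $Z$. By Lemma~\ref{l.flow}, $m$ has
Lebesgue disintegration along $\cW^c$. The flow $\psi_t$ of $Z$ commutes with $f$, and it
permutes the leaves of $\cW^u$ in the same way as $\varphi_t$.

\subsection{Choosing the shear}

Fix a closed orbit $\gamma$ of $\varphi_t$, and choose $T$ to be a rational multiple of its
period. All points of $\gamma$ then have the same period $q$ under $\varphi_T$. Pick
$p,p'\in\gamma$ on different $\varphi_T$-orbits, and let $R=D\varphi_{qT}|E^u_p$.

Take a small box around $p$ that contains no other point of these two orbits. It has
coordinates $(u,y)\in\RR^k\times\RR^{k+1}$, centered at $p$, in which the local leaves of
$\cW^u$ are the level sets of $y$ and $\gamma$ lies in $\{u=0\}$. Replacing $u_1$ by a primitive
of the density of $m$, we also arrange that $m=du\,dy$.

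Choose a traceless $k\times k$ matrix $b$ such that $s\mapsto\tr(e^{sb}R)$ is not constant. If
$R$ is not scalar, take $\tr(bR)\neq0$. Otherwise take
$b=\operatorname{diag}(1,-1,0,\dots,0)$. Since $k\ge2$, there is a divergence-free vector field
on $\RR^k$ with small support that equals $bu$ near the origin. Multiply it by a bump function
of $y$ equal to $1$ near $0$, and let $h$ be the time-$s$ map, for a small $s\ne0$ with
$\tr(e^{sb}R)\ne\tr R$. Choosing first $T$ and then $s$, we make $f=h\circ\varphi_T$ as
$C^\infty$ close to $\varphi_1$ as we like.

The map $h$ fixes $\gamma$ pointwise. So $Z=X_0$ along $\gamma$, and $p'=\psi_t(p)$ for some
$t$. Both points are fixed by $f^q$, and
$$
\tr\big(Df^q|E^u_p\big)=\tr(e^{sb}R)\ne\tr R=\tr\big(Df^q|E^u_{p'}\big).
$$
Since $\psi_t$ commutes with $f^q$, its restriction $\cW^u(p)\to\cW^u(p')$ cannot be a $C^1$
diffeomorphism near $p$. This restriction is a holonomy map of the center foliation, so
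$\cW^c$ is not $C^1$.

Finally, suppose that $f$ were the time-one map of a $C^1$ flow. Its generator would be
continuous and $Df$-invariant, hence equal to $gZ$ for a continuous invariant function $g$. By
ergodicity, $g$ would be a nonzero constant. Then $\psi_t$ would be a $C^1$ diffeomorphism,
which we have just excluded. This proves Theorem~\ref{t.E}. \qed

\end{document}
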